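\documentclass[journal,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\math bf{h}}
\renewcommand{\h}{\mathbf{h}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\add}{\mathrel{{+}{=}}}

\begin{document}
\title{Lifted Multiplicity Codes\\ and a Dimension-Free Weil Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weil's bound on character sums controls the eigenvalues of an abelian Cayley graph whose generators lie on a polynomial curve over $\F_q$. We extend it to non-commutative groups of polynomial automorphisms of $\F_q^n$. The resulting bound on the operator norm is $O(\sqrt q)$, with a constant that depends on the degrees of the polynomials but not on $n$. The proof attaches a lifted multiplicity code to the graph, finds its dimension by counting good monomials, and compares this dimension with that of a product of two subcodes.

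As a consequence, we prove Ustimenko's conjecture that every nontrivial eigenvalue of the Lazebnik--Ustimenko graph $D(k,q)$ is at most $2\sqrt q$ in absolute value. We also construct Cayley graphs of fixed degree $d$ with second eigenvalue $O(\sqrt d)$ on infinitely many alternating groups and on special linear groups of unbounded rank, improving the bound $d^{1/2+o(1)}$. Finally, we show that the cubic Feistel cipher over a large prime field $\F_p$, with independent round keys, is almost $t$-wise independent after $O(t)$ rounds for every $t\le p^2-2$.
\end{abstract}

\section{Introduction}
The \emph{second eigenvalue} of a regular graph governs its expansion and the mixing time of its random walk. For a connected $d$-regular graph $\G$, let $\lambda(\G)$ be the largest absolute value of an eigenvalue other than $\pm d$. For fixed $d$ one has $\lambda(\G)\ge 2\sqrt{d-1}-o(1)$ as the graph grows~\cite{nilli}. Graphs with $\lambda(\G)\le2\sqrt{d-1}$ are called Ramanujan.

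Highly symmetric graphs with $\lambda(\G)=O(\sqrt d)$ have two main sources. One is \emph{Weil's bound} on character sums~\cite{weil}. It applies to abelian groups, and with more work to groups of small dimension whose representations can be listed. The degree of these graphs grows with their size. The other source is the theory of \emph{automorphic forms}, which gives Ramanujan Cayley graphs of fixed degree on $\mathrm{PGL}_2$ and $\mathrm{PSL}_2$ over finite fields~\cite{lps,morgenstern}.

Many natural graphs are defined by polynomials of low degree in a large number of variables, and for these much less is known. A prominent case is the family $D(k,q)$ of Lazebnik and Ustimenko~\cite{lu}. Ustimenko conjectured that its components satisfy $\lambda\le2\sqrt q$ for all $k$ and $q$, and this has been verified for small $k$~\cite{msw,gt}. Similarly, alternating groups and linear groups of unbounded rank are known to be expanders~\cite{kassabovS,kassabovU}, but the available eigenvalue bound $d^{1/2+o(1)}$~\cite{jmrw} is not of optimal order.

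\emph{Lifted multiplicity codes}~\cite{wu,liwootters} come from a different area. They combine lifted codes~\cite{gks}, whose words have low degree on each line, with multiplicity codes~\cite{ksy}, whose symbols record derivatives. Holzbaur, Polyanskaya, Polyanskii, Vorobyev, and Yaakobi~\cite{hppvy} determined how large they are in any number of variables. They split each exponent into a multiple of $q$ and a remainder, and count the \emph{good monomials}, which satisfy all line constraints. With derivatives of order below $s$, these monomials fill the available space up to a fraction $O(1/s)$.

Codes with low-degree constraints on coset graphs and complexes have been studied in~\cite{dlz,kt,li}. There, expansion is used to prove properties of the code. We argue in the opposite direction and deduce expansion from the size of the code.

\subsection{Our contribution}
We view the edges of a bipartite graph as points and its vertices as lines, and define a lifted multiplicity code on this configuration. For graphs given by polynomial automorphisms, the count of good monomials again determines the dimension up to a fraction $O(1/s)$. An eigenvalue that is too large would give two subcodes whose product does not fit into the code. This leads to the following results.

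\begin{theorem*}[Dimension-free Weil bound and applications]\ \\
\textbf{Polynomial families:} Let $g_T$ be a polynomial automorphism of $\F_q^n$ that depends polynomially on a parameter $T$, with $g_0=\mathrm{id}$. Let $g_T$ and $g_T^{-1}$ have degree at most $r$ in $T$ and at most $\delta$ in the coordinates. Then every nontrivial irreducible unitary representation $\pi$ of $\langle g_a:a\in\F_q\rangle$ satisfies
\[
\Bigl\|\sum_{a\in\F_q}\pi(g_a)\Bigr\|\le\bigl(r(\delta+1)-1\bigr)\sqrt q .
\]
\textbf{Ustimenko's conjecture:} For all $k\ge2$ and all prime powers $q$, every component of $D(k,q)$ has $\lambda\le2\sqrt q$.\\
\textbf{Cayley graphs:} Let $q\ge9$, $d=2q$, $n\ge4$, and $e\ge1$. The groups $\Alt(q^n)$ and $\SL_n(\F_{q^e})$ have explicit Cayley graphs of degree $d$ with $\lambda\le508\sqrt d$.\\
\textbf{Block ciphers:} For a prime $p\ge5$ and $t\le p^2-2$, the cubic Feistel cipher on $\F_p^2$ with $2r$ independent round keys is $\frac12p^t(39/\sqrt p)^r$-close to $t$-wise independent.
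\end{theorem*}

Table~\ref{tab} compares these statements with earlier ones. Some comments are in order.
\begin{itemize}
\item The bound does not depend on $n$ or on the dimension of $\pi$. Hence $q$ can stay fixed while the group grows. Its finer form, Theorem~\ref{th:family}, contains Weil's bound with the exact constant.
\item As in~\cite{hppvy}, we bound a lifted multiplicity code by its good monomials, and the loss in this count vanishes as the multiplicity grows. We do not need their finer estimates for fixed multiplicity.
\item Several other ideas are classical. Theorem~\ref{th:criterion} is a Hodge index inequality. Such inequalities were used to prove Weil's theorem in~\cite{mattucktate}, and their derivation from the Brunn--Minkowski inequality via lowest terms is due to~\cite{okounkov,kk}. The infinite product in Proposition~\ref{pr:flows} solves Lang's equation~\cite{lang}. The configuration of lines was suggested by the supersingular locus of Hilbert modular surfaces~\cite{stamm}. The proofs below use no algebraic geometry.
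\item The Cayley graphs are optimal only up to a constant factor, and we treat $\Alt(N)$ only when $N$ is a power of $q$.
\end{itemize}

\begin{table}[t]
\centering
\caption{The best earlier results known to us, and the new ones.}
\label{tab}
\begin{tabular}{lll}
Object & Earlier & This work\\ \hline
$D(k,q)$ & $2\sqrt q$, small $k$~\cite{msw,gt} & $2\sqrt q$, all $k$\\
$\Alt(q^n)$, $\SL_n$ & $d^{1/2+o(1)}$~\cite{jmrw} & $O(\sqrt d)$
\end{tabular}
\end{table}

\subsection{Outline}
Section~\ref{s:prelim} defines polynomial families and the codes. Section~\ref{s:codes} computes the dimension of the codes, and Section~\ref{s:eig} turns this into eigenvalue bounds. Sections~\ref{s:lu}, \ref{s:cayley}, and~\ref{s:cipher} treat the graphs $D(k,q)$, Cayley graphs, and block ciphers. Section~\ref{s:concl} lists open questions. The appendices identify the groups that occur in the applications.

\section{Preliminaries}\label{s:prelim}
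\subsection{Notation}
Throughout, $q$ is a power of a prime $p$. Capital letters denote variables, and $\Z=(Z_1,\dots,Z_n)$. A \emph{polynomial map} over a ring $R$ is an element of $R[\Z]^n$. Products of maps are compositions, with the rightmost map applied first. We write $z_i\add f$ for the map that adds $f$ to the coordinate $z_i$ and fixes the other coordinates. The symbol $\|\cdot\|$ denotes the Euclidean norm or the operator norm. A function is \emph{balanced} if its values sum to zero.

For a connected regular bipartite graph $\G=(L,R,E)$, the number $\lambda(\G)$ is the least $\lambda$ such that
\begin{equation}\label{eq:lambda}
\Bigl|\sum_{\alpha\beta\in E}\varphi(\alpha)\psi(\beta)\Bigr|\le\lambda\|\varphi\|\|\psi\|
\end{equation}
for all balanced $\varphi:L\to\mathbb R$ and $\psi:R\to\mathbb R$.

\subsection{Polynomial families and flows}
\begin{defn}[Family, flow]
A \emph{family} is a polynomial map $g_T$ over $\F_q[T]$ that has an inverse $g_T^{-1}$ over $\F_q[T]$ and satisfies $g_0=\mathrm{id}$. It is a \emph{flow} if $g_Sg_T=g_{S+T}$ holds as a polynomial identity.
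\end{defn}

Each $a\in\F_q$ gives a permutation $g_a$ of $\F_q^n$.

\begin{defn}[Slope]
Let $D\ge0$ be an integer. A polynomial map over $\F_q[S,T]$ has \emph{slope at most $D$} if $i\le Dj$ for every monomial $S^iT^j$ in its coefficients. A family $g_T$ has \emph{slope at most $D$} if this holds for both $g_{S+T}^{-1}g_S$ and $g_{S+T}g_S^{-1}$.
\end{defn}

The monomials with $i\le Dj$ span a ring. Hence the slope of a map does not increase when it is composed with a polynomial map over $\F_q$.

\begin{lemma}\label{lem:degree}
If $g_T$ and $g_T^{-1}$ have degree at most $r\ge1$ in $T$ and at most $\delta$ in $\Z$, then the family has slope at most $r(\delta+1)-1$.
\end{lemma}
\begin{proof}
Both compositions have total degree at most $r+\delta r$ in $(S,T)$. Both equal the identity at $T=0$, so every monomial that contains $S$ also contains $T$.
\end{proof}

\subsection{Lifted multiplicity codes on graphs}
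A \emph{labeled graph} is a finite connected $q$-regular bipartite graph $\G=(L,R,E)$ with two labels $a_e,b_e\in\F_q$ on each edge. We require that the labels $a_e$ are distinct at each left vertex, and that the labels $b_e$ are distinct at each right vertex. Put
\[
\nu(X)=X+X^q+X^{q^2}+\cdots .
\]
For $a\in\F_q$, the substitution $A=a+\nu(X)$ sends $A-A^q$ to $X$. It sends a polynomial with a zero of order $k$ at $a$ to $X^k$ times a unit of $\F_q[[X]]$. In particular, it is injective on $\F_q[A]$.

Fix integers $\kappa_L,\kappa_R\ge0$. For a vertex $\gamma$, let $\kappa_\gamma$ be $\kappa_L$ or $\kappa_R$ according to its side. The same convention applies to other pairs of parameters.

\begin{defn}[Lifted multiplicity code]\label{def:code}
A \emph{codeword} $f$ assigns power series
\[
f_\alpha=\sum_{j\ge0}f_{\alpha,j}(A)Y^j,\qquad f_\beta=\sum_{j\ge0}f_{\beta,j}(B)X^j
\]
to the vertices $\alpha\in L$ and $\beta\in R$. The \emph{layers} $f_{\gamma,j}$ are polynomials over $\F_q$, and two conditions hold.
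\begin{enumerate}
\item For each edge $e=\alpha\beta$, substituting $A=a_e+\nu(X)$ in $f_\alpha$ and $B=b_e+\nu(Y)$ in $f_\beta$ gives the same series $f_e\in\F_q[[X,Y]]$.
\item There is a constant $c$ such that $\deg f_{\gamma,j}\le c+\kappa_\gamma j$ for all $\gamma$ and $j$.
\end{enumerate}
The set of codewords is denoted by $\C$. The \emph{value} of $f$ at $e$ is $f_e(0,0)$.
\end{defn}

The code $\C$ is an $\F_q$-algebra under vertexwise multiplication. It contains a codeword $X$, equal to $A-A^q$ on the left and to $X$ on the right. Symmetrically, it contains a codeword $Y$.

\begin{example}
Let $\G$ be the incidence graph of the rows and columns of $\F_q^2$. A bivariate polynomial gives a codeword. The series $f_e$ encodes its Hasse derivatives at the point $e$, and $f_{\gamma,j}$ is the $j$th transversal derivative, in the coordinate $X$ or $Y$, restricted to the line $\gamma$. Unlike~\cite{hppvy}, we keep derivatives of all orders and allow their degrees to grow linearly.
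\end{example}

\begin{lemma}\label{lem:inj}
For every edge $e$, the homomorphism $f\mapsto f_e$ is injective.
\end{lemma}
\begin{proof}
If $f_e=0$, then $f$ vanishes at both ends of $e$, and so on all adjacent edges. The graph is connected.
\end{proof}

\begin{defn}[Separating code]
The code $\C$ is \emph{separating} if for every edge $e$ some codeword $\phi^e$ has value $1$ at $e$ and value $0$ at all other edges.
\end{defn}

\section{Analysis of lifted multiplicity codes}\label{s:codes}
In this section $\C$ is separating and $\kappa_L\kappa_R<q^2$. Choose positive integers $h_L,h_R$ such that
\begin{equation}\label{eq:d}
d_L:=qh_R-\kappa_Lh_L>0,\qquad d_R:=qh_L-\kappa_Rh_R>0 .
\end{equation}
This is possible because $\kappa_L\kappa_R<q^2$, and positive multiples of a solution are again solutions. For an integer $s$, let
\[
\C_s=\{f\in\C:\ \deg f_{\gamma,j}\le sd_\gamma+\kappa_\gamma j\text{ for all }\gamma,j\}.
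\]
A negative degree bound means that the layer is zero. We have $\C=\bigcup_s\C_s$ and $\C_s\C_{s'}\subseteq\C_{s+s'}$. The $O$-notation refers to $s\to\infty$ with all other data fixed.

Dimensions will be expressed through the symmetric bilinear form on $\mathbb R^{L\cup R}$ with
\begin{equation}\label{eq:form}
\langle\m,\m\rangle=2\sum_{\alpha\beta\in E}m_\alpha m_\beta-\sum_\gamma\kappa_\gamma m_\gamma^2 .
\end{equation}
Let $\h$ be the vector equal to $h_L$ on $L$ and to $h_R$ on $R$. By~\eqref{eq:d},
\begin{equation}\label{eq:hm}
\langle\h,\m\rangle=\sum_\gamma d_\gamma m_\gamma .
\end{equation}

\subsection{Computing the number of good monomials}
\begin{defn}[Good monomial]
The monomial $X^IY^J$ is \emph{$s$-good} if $qI\le sd_L+\kappa_LJ$ and $qJ\le sd_R+\kappa_RI$.
\end{defn}

At a left vertex, $X^IY^J$ has a single nonzero layer. It has index $J$ and degree $qI$. The situation on the right is symmetric, so $s$-good monomials belong to $\C_s$. We multiply them by the codewords $\phi^e$. In the splitting of exponents used in~\cite{hppvy}, the monomial $X^IY^J$ corresponds to the multiple of $q$, and $\phi^e$ corresponds to the remainder.

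\begin{lemma}\label{lem:lower}
We have $\dim\C_s\ge\frac12\langle\h,\h\rangle s^2-O(s)$.
\end{lemma}
\begin{proof}
The $s$-good monomials are the lattice points of $s\Delta$, where $\Delta$ is the quadrilateral with vertices
\[
(0,0),\quad(d_L/q,0),\quad(h_R,h_L),\quad(0,d_R/q).
\]
Its area is $(d_Lh_L+d_Rh_R)/(2q)$. Since $|E|=q|L|=q|R|$, equation~\eqref{eq:hm} gives $|E|\cdot\operatorname{area}(\Delta)=\frac12\langle\h,\h\rangle$.

Choose $c$ with $\phi^e\in\C_c$ for all $e$. Then $X^IY^J\phi^e\in\C_s$ whenever $X^IY^J$ is $(s-c)$-good. It remains to check that these codewords are linearly independent. The matrix of series $(\phi^e_{e'})_{e,e'\in E}$ is the identity modulo $(X,Y)$, so it is invertible over $\F_q[[X,Y]]$. Hence the $\phi^e$ are independent over $\F_q[X,Y]$.
\end{proof}

\subsection{Dimension of the code and its subcodes}
For a vector $\m$ of nonnegative integers, let $\C_s(\m)$ consist of those $f\in\C_s$ with $f_{\gamma,j}=0$ for all $\gamma$ and all $j<m_\gamma$. Clearly
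\begin{equation}\label{eq:prod}
\C_s(\m)\,\C_{s'}(\m')\subseteq\C_{s+s'}(\m+\m').
\end{equation}

\begin{lemma}\label{lem:codim}
Let $s\ge0$, and let $qm_\alpha\le sd_R$ for all $\alpha\in L$. Then the codimension of $\C_s(\m)$ in $\C_s$ is at most
\[
s\langle\h,\m\rangle-\tfrac12\langle\m,\m\rangle+\sum_\gamma m_\gamma .
\]
\end{lemma}
\begin{proof}
First impose the conditions at the left vertices. Layer $j$ at such a vertex costs at most $sd_L+\kappa_Lj+1$ linear conditions.

Now $f_e$ is divisible by $Y^{m_\alpha}$ for every edge $e=\alpha\beta$. Hence every layer at $\beta\in R$ is divisible by $\prod_{e=\alpha\beta}(B-b_e)^{m_\alpha}$. So layer $j$ at $\beta$ costs at most
\[
sd_R+\kappa_Rj+1-\sum_{\alpha:\,\alpha\beta\in E}m_\alpha
\]
further conditions, and this number is positive by assumption. The total is at most
\[
\sum_\gamma\bigl(sd_\gamma m_\gamma+\tfrac12\kappa_\gamma m_\gamma^2+m_\gamma\bigr)-\sum_{\alpha\beta\in E}m_\alpha m_\beta .
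\]
Apply~\eqref{eq:form} and~\eqref{eq:hm}.
\end{proof}

\begin{lemma}\label{lem:divide}
Put $\xi=X^{h_R}Y^{h_L}$. For all integers $s$ and $r\ge0$, we have $\C_s(r\h)=\xi^r\C_{s-r}$.
\end{lemma}
\begin{proof}
By~\eqref{eq:d} we have $\xi\in\C_1(\h)$, which gives one inclusion. Let $f\in\C_s(r\h)$ and $\alpha\in L$. The series $f_e$ is divisible by $X^{rh_R}$ on each edge at $\alpha$. So every layer of $f_\alpha$ is divisible by $(A-A^q)^{rh_R}$. Moreover, $f_\alpha$ is divisible by $Y^{rh_L}$. Layer $j$ of $f_\alpha/\xi^r$ has degree at most
\[
sd_L+\kappa_L(j+rh_L)-qrh_R=(s-r)d_L+\kappa_Lj .
\]
The same argument applies on the right. The quotients agree on the edges because $\F_q[[X,Y]]$ is a domain.
\end{proof}

\begin{proposition}[Dimension of the code]\label{pr:dim}
Every $\C_s$ is finite-dimensional, and $\dim\C_s=\frac12\langle\h,\h\rangle s^2+O(s)$.
\end{proposition}
\begin{proof}
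For all sufficiently negative $s$, the degree bounds force $\C_s=\C_s(\h)=\xi\C_{s-1}$. Elements of such a $\C_s$ are divisible by every power of $\xi$, so $\C_s=0$. For any $s$, the space $\C_s(\h)\cong\C_{s-1}$ has finite codimension in $\C_s$. Hence all $\C_s$ are finite-dimensional.

For large $s$, Lemmas~\ref{lem:codim} and~\ref{lem:divide} give
\[
\dim\C_s-\dim\C_{s-1}\le s\langle\h,\h\rangle+O(1).
\]
Summing over $s$ gives the upper bound. The lower bound is Lemma~\ref{lem:lower}.
\end{proof}

\section{Eigenvalue bounds}\label{s:eig}
\subsection{From codes to eigenvalues}
We use the Brunn--Minkowski inequality in the plane~\cite{gardner}. It states that nonempty compact sets $P,P'\subset\mathbb R^2$ satisfy $\operatorname{area}(P+P')^{1/2}\ge\operatorname{area}(P)^{1/2}+\operatorname{area}(P')^{1/2}$.

\begin{lemma}\label{lem:bm}
Let $W,W'\subset\F_q[[X,Y]]$ be nonzero subspaces of finite dimension. The products $X^iY^jww'$ with $i,j\in\{0,1\}$, $w\in W$, and $w'\in W'$ span a space of dimension at least $4\min(\dim W,\dim W')$.
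\end{lemma}
\begin{proof}
Order monomials by total degree, and break ties lexicographically. Each nonzero series has a lowest exponent, and lowest exponents add under multiplication. By Gaussian elimination, a space of dimension $k$ has exactly $k$ different lowest exponents. Let $\Lambda,\Lambda'\subset\mathbb Z^2$ be the sets of lowest exponents of $W$ and $W'$. The span in question has dimension at least $|\Lambda+\Lambda'+\{0,1\}^2|$. This number is the area of the sum of $\Lambda+[0,1]^2$ and $\Lambda'+[0,1]^2$. It is therefore at least $(|\Lambda|^{1/2}+|\Lambda'|^{1/2})^2$.
\end{proof}

\begin{theorem}\label{th:criterion}
If the code of a labeled graph $\G$ is separating, then $\lambda(\G)\le\sqrt{\kappa_L\kappa_R}$.
\end{theorem}
\begin{proof}
Since $\lambda(\G)\le q$, we may assume $\kappa_L\kappa_R<q^2$. Let $\w$ be an integer vector that is balanced on $L$ and on $R$. We claim that $\langle\w,\w\rangle\le0$. Suppose not.

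Choose $h_L,h_R\ge\max_\gamma|w_\gamma|$ as in~\eqref{eq:d}, and an integer $M\ge2$ with $Md_R\ge2qh_L$. By~\eqref{eq:hm} we have $\langle\h,\w\rangle=0$. Consider the subcodes
\[
W^{\pm}=\C_{Ms}\bigl(s(\h\pm\w)\bigr).
\]
The choice of $M$ allows us to apply Lemma~\ref{lem:codim}. Together with Proposition~\ref{pr:dim}, it gives
\begin{align}
\dim W^\pm&\ge s^2\Bigl(\tfrac{M^2}2\langle\h,\h\rangle-M\langle\h,\h\pm\w\rangle\notag\\
&\qquad\quad+\tfrac12\langle\h\pm\w,\h\pm\w\rangle\Bigr)-O(s)\notag\\
&=\tfrac{s^2}2\bigl((M-1)^2\langle\h,\h\rangle+\langle\w,\w\rangle\bigr)-O(s).\label{eq:W}
\end{align}
In particular, both spaces are nonzero for large $s$.

By~\eqref{eq:prod} and Lemma~\ref{lem:divide},
\[
W^+W^-\subseteq\C_{2Ms}(2s\h)=\xi^{2s}\C_{2(M-1)s}.
\]
Choose $c$ with $1,X,Y,XY\in\C_c$. After multiplication by these four codewords, the products lie in $\xi^{2s}\C_{2(M-1)s+c}$. By Proposition~\ref{pr:dim}, this space has dimension
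\[
2s^2(M-1)^2\langle\h,\h\rangle+O(s).
\]
On the other hand, Lemma~\ref{lem:inj} embeds $\C$ in $\F_q[[X,Y]]$. By Lemma~\ref{lem:bm} and~\eqref{eq:W}, the same space has dimension at least
\[
2s^2\bigl((M-1)^2\langle\h,\h\rangle+\langle\w,\w\rangle\bigr)-O(s).
\]
For large $s$ this is a contradiction, which proves the claim.

By homogeneity and continuity, the claim extends to real vectors. Thus all balanced $\varphi$ and $\psi$ satisfy
\[
2\sum_{\alpha\beta\in E}\varphi(\alpha)\psi(\beta)\le\kappa_L\|\varphi\|^2+\kappa_R\|\psi\|^2 .
\]
Replace $(\varphi,\psi)$ by $(\pm\tau\varphi,\psi/\tau)$ and take the infimum over $\tau>0$. This gives~\eqref{eq:lambda} with $\lambda=\sqrt{\kappa_L\kappa_R}$.
\end{proof}

\subsection{Codewords from two flows}
Let $U$ and $V$ be flows on $\F_q^n$. Suppose that $U_{-S}V_TU_S$ has slope at most $D_1$ and that $V_{-S}U_TV_S$ has slope at most $D_2$. Let $\Omega\subseteq\F_q^n$ be an orbit of the group generated by all $U_a$ and $V_b$ with $a,b\in\F_q$.

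Take two copies of $\F_q\times\Omega$ as left and right vertices. Each triple $(a,b,\z)\in\F_q^2\times\Omega$ is an edge with labels $a$ and $b$. It joins the left vertex $(b,U_{-a}\z)$ to the right vertex $(a,V_{-b}\z)$. Every left vertex meets one edge for each $a$, and every right vertex meets one edge for each $b$. Let $\G$ be a connected component. It is a labeled graph.

\begin{proposition}\label{pr:flows}
For $\kappa_L=qD_1$ and $\kappa_R=D_2$, the code of $\G$ is separating.
\end{proposition}
\begin{proof}
We construct $n+2$ codewords whose values at the edge $(a,b,\z)$ are $a,b,z_1,\dots,z_n$. Since $\C$ is an algebra, polynomial interpolation then gives every $\phi^e$.

For the value $a$, assign $A$ to each left vertex and $a+\nu(X)$ to each right vertex $(a,\mathbf u)$. The value $b$ is obtained symmetrically. For the other values, put
\[
\Pi^{(J)}=U_XV_Y\,U_{X^q}V_{Y^q}\cdots U_{X^{q^J}}V_{Y^{q^J}} .
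\]
Polynomial maps preserve congruences modulo any ideal. So $\Pi^{(J)}(\z)\equiv\Pi^{(J-1)}(\z)$ modulo $(X,Y)^{q^J}$. Hence $\Pi^{(J)}(\z)$ converges to some $\Pi_\z\in\F_q[[X,Y]]^n$, whose constant term is $\z$. We show that the coordinates of $\Pi_\z$ are the edge series of $n$ codewords.

\emph{Left vertices.} For $j\ge0$, let
\[
K_j=U_{-A^{q^{j+1}}}\,V_{Y^{q^j}}\,U_{A^{q^{j+1}}} .
\]
To the left vertex $(b,\mathbf u)$ assign the limit of $U_AK_0\cdots K_J(\mathbf u)$. This limit exists in $\F_q[A][[Y]]^n$, because $K_J$ is the identity modulo $Y^{q^J}$.

The coefficients of each $K_j$ lie in the ring spanned by the monomials $A^iY^l$ with $i\le qD_1l$. So do the coordinates of $K_0\cdots K_J(\mathbf u)$. Applying $U_A$ raises this degree bound by at most $\deg_TU_T$. Hence layer $l$ of the limit has degree at most $\deg_TU_T+\kappa_Ll$.

With $X=A-A^q$ we have $X^{q^j}=A^{q^j}-A^{q^{j+1}}$. The flow identity therefore gives
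\[
U_AK_0\cdots K_J=\Pi^{(J)}\,U_{A^{q^{J+1}}} .
\]
Substitute $A=a+\nu(X)$. Then $A^{q^{J+1}}\equiv a$ modulo $X^{q^{J+1}}$. So the series at $(b,\mathbf u)$ becomes $\Pi_{U_a\mathbf u}$, and $(a,b,U_a\mathbf u)$ is exactly the edge with label $a$ at this vertex.

\emph{Right vertices.} Let
\[
K'_j=V_{-B^{q^j}}\,U_{X^{q^j}}\,V_{B^{q^j}} .
\]
To the right vertex $(a,\mathbf u)$ assign the limit of $V_BK'_0\cdots K'_J(\mathbf u)$. The coefficients of $K'_j$ involve only monomials $B^iX^l$ with $i\le D_2l$. As before, layer $l$ of the limit has degree at most $\deg_TV_T+\kappa_Rl$. With $Y=B-B^q$ we have
\[
V_BK'_0\cdots K'_J=\Pi^{(J)}\,V_{B^{q^{J+1}}} .
\]
So the substitution $B=b+\nu(Y)$ gives $\Pi_{V_b\mathbf u}$. Thus both ends of each edge $(a,b,\z)$ give $\Pi_\z$.
\end{proof}

\begin{theorem}[Two flows]\label{th:flows}
Let $\varphi,\psi:\Omega\to\mathbb R$ be balanced. If $\varphi$ is invariant under all $U_a$ and $\psi$ is invariant under all $V_b$, then
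\[
\Bigl|\sum_{\z\in\Omega}\varphi(\z)\psi(\z)\Bigr|\le\sqrt{\frac{D_1D_2}{q}}\;\|\varphi\|\|\psi\| .
\]
\end{theorem}
\begin{proof}
The edge set $E$ of $\G$ is an orbit of the group generated by the maps $(a,b,\z)\mapsto(a+c,b,U_c\z)$ and $(a,b,\z)\mapsto(a,b+c,V_c\z)$. The projection $E\to\Omega$ is equivariant, so all its fibers have the same size $\mu$.

The pullback of $\varphi$ to $E$ is constant on the edges at each left vertex. It defines a balanced function $\varphi'$ on $L$ with $q\|\varphi'\|^2=\mu\|\varphi\|^2$. In the same way $\psi$ defines $\psi'$ on $R$. Proposition~\ref{pr:flows} and Theorem~\ref{th:criterion} give
\begin{align*}
\mu\Bigl|\sum_{\z}\varphi(\z)\psi(\z)\Bigr|&=\Bigl|\sum_{\alpha\beta\in E}\varphi'(\alpha)\psi'(\beta)\Bigr|\\
&\le\sqrt{qD_1D_2}\;\frac{\mu}{q}\,\|\varphi\|\|\psi\| .\qedhere
\end{align*}
\end{proof}

\subsection{Polynomial families}
\begin{theorem}[Dimension-free Weil bound]\label{th:family}
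Let $g_T$ be a family of slope at most $D$, and let $\Gamma$ be the permutation group generated by the $g_a$ with $a\in\F_q$. Let $\pi$ be a finite-dimensional unitary representation of $\Gamma$, and let $P$ be the orthogonal projection onto its invariant vectors. Then
\[
\Bigl\|\frac1q\sum_{a\in\F_q}\pi(g_a)-P\Bigr\|\le\frac{D}{\sqrt q}.
\]
\end{theorem}
\begin{proof}
It suffices to treat the regular representation. Let $g_T$ act diagonally on $q^n$ copies of $\F_q^n$. This does not change the slope. The tuple that lists all points of $\F_q^n$ has trivial stabilizer. So we may assume that $\Gamma$ has a regular orbit $\Omega_0$.

Add a coordinate $Z_0$, and put
\[
U_T(Z_0,\Z)=(Z_0+T,\Z),\qquad\Phi(Z_0,\Z)=(Z_0,g_{Z_0}\Z).
\]
Then $U_T$ and $V_T=\Phi^{-1}U_T\Phi$ are flows. The map $U_{-S}V_TU_S$ sends $(Z_0,\Z)$ to
\[
\bigl(Z_0+T,\ g_{Z_0+S+T}^{-1}\,g_{Z_0+S}\Z\bigr).
\]
The map $\Phi V_{-S}U_TV_S\Phi^{-1}$ sends it to
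\[
\bigl(Z_0+T,\ g_{Z_0+S+T}\,g_{Z_0+S}^{-1}\Z\bigr).
\]
Hence we can take $D_1=D_2=D$. Since $g_0=\mathrm{id}$, the set $\Omega=\F_q\times\Omega_0$ is a single orbit of the two flows.

Let $f_1,f_2:\Omega_0\to\mathbb R$ be balanced. Apply Theorem~\ref{th:flows} to $\varphi(a,\z)=f_1(\z)$ and $\psi(a,\z)=f_2(g_a\z)$. This gives
\[
\Bigl|\sum_{a,\z}f_1(\z)f_2(g_a\z)\Bigr|\le D\sqrt q\,\|f_1\|\|f_2\| .
\]
A real operator has the same norm on real and on complex vectors, so the theorem follows.
\end{proof}

With Lemma~\ref{lem:degree}, this proves the first part of the theorem in the introduction.

\begin{example}
Let $F\in\F_q[T]$ be nonconstant with $F(0)=0$, and let $g_T(Z)=Z+F(T)$. The slope is at most $\deg F-1$. So $|\sum_a\chi(F(a))|\le(\deg F-1)\sqrt q$ for every additive character $\chi$ that is nontrivial on the values of $F$. This is Weil's bound.
\end{example}

\section{Lazebnik--Ustimenko graphs}\label{s:lu}
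\subsection{Preliminaries and prior work}
\begin{defn}[The graph $D(k,q)$, {\cite{lu}}]
The two sides of $D(k,q)$ are copies of $\F_q^k$, called points and lines. A point $\mathbf x$ is adjacent to a line $\mathbf y$ if, for $2\le i\le k$,
\[
x_i+y_i=\begin{cases}
x_1y_{i-1}&i=2,3,\\
y_1x_{i-2}&i\ge4,\ i\equiv0,1\pmod4,\\
x_1y_{i-2}&i\ge4,\ i\equiv2,3\pmod4.
\end{cases}
\]
\end{defn}

This is the usual re-indexed form of the equations in~\cite{lu}. The graph is $q$-regular and has girth at least $k+4$. Its components give the densest known graphs for most values of the girth~\cite{luw}.

Ustimenko's conjecture, as recorded in~\cite{msw}, states that each component has second eigenvalue at most $2\sqrt q$. The cases $k=2,3$ are classical. The case $k=4$ was proved in~\cite{msw}, and the case $k=5$ with $q$ odd in~\cite{gt}. These proofs work with the representations of one particular group. For fixed $q$ and large $k$, the conjectured bound is close to the lower bound $2\sqrt{q-1}-o(1)$.

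\subsection{Eigenvalues from lifted multiplicity codes}
\begin{lemma}\label{lem:shear}
Split the coordinates into two blocks $\mathbf x$ and $\mathbf y$. For polynomial maps $F$ and $G$ between the blocks, let
\[
U_T(\mathbf x,\mathbf y)=(\mathbf x,\mathbf y+TF(\mathbf x)),\ \
V_T(\mathbf x,\mathbf y)=(\mathbf x+TG(\mathbf y),\mathbf y).
\]
If $\deg F\le\delta_F$ and $\deg G\le\delta_G$, then Theorem~\ref{th:flows} applies with $D_1=\delta_G+1$ and $D_2=\delta_F+1$.
\end{lemma}
\begin{proof}
The map $U_{-S}V_TU_S$ sends $(\mathbf x,\mathbf y)$ to $(\mathbf x',\mathbf y')$, where
\[
\mathbf x'=\mathbf x+TG(\mathbf y+SF(\mathbf x)),\quad\mathbf y'=\mathbf y+S\bigl(F(\mathbf x)-F(\mathbf x')\bigr).
\]
Every monomial $S^iT^j$ of $\mathbf x'-\mathbf x$ has $j\ge1$ and $i\le\delta_Gj$. The same then holds for $F(\mathbf x)-F(\mathbf x')$. Multiplying by $S$ gives $i\le(\delta_G+1)j$. The bound on $D_2$ is symmetric.
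\end{proof}

\begin{theorem}[Ustimenko's conjecture]\label{th:lu}
For all $k\ge2$ and all prime powers $q$, every component of $D(k,q)$ has $\lambda\le2\sqrt q$.
\end{theorem}
\begin{proof}
Within $\{1,\dots,k\}$, define
\begin{align*}
I&=\{1\}\cup\{i:\ i\equiv2,3\pmod 4\},\\
I'&=\{2\}\cup\{i:\ i\equiv0,1\pmod 4\}.
\end{align*}
Record an edge $(\mathbf x,\mathbf y)$ by the coordinates $(x_i)_{i\in I}$ and $(y_i)_{i\in I'}$. The record contains $x_1$, $y_1$, and at least one of $x_i,y_i$ for each $i$. So it determines the edge.

For $i\in I'\setminus\{1\}$, the $i$th equation has the form $x_i+y_i=y_1x_j$ with $j\in I$. Fix the point and move to its neighbor with first coordinate $y_1+a$. On the record, this adds $a$ to $y_1$ and $ax_j$ to $y_i$. It is the map $U_a$ of Lemma~\ref{lem:shear} for an affine $F$.

For $i\in I\setminus\{1\}$, the $i$th equation has the form $x_i+y_i=x_1y_j$ with $j\in I'$. So fixing the line and changing $x_1$ acts as $V_b$ for an affine $G$. Thus $D_1=D_2=2$.

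The edges of a component form one orbit $\Omega$. Balanced functions on its points and on its lines pull back to balanced invariant functions on $\Omega$, and the norms are multiplied by $\sqrt q$. Theorem~\ref{th:flows} now gives~\eqref{eq:lambda} with $\lambda=q\sqrt{4/q}=2\sqrt q$.
\end{proof}

\begin{remark}
These affine flows are closely related to $\SL_2$ over $\F_q[t]$. An automorphic proof of Theorem~\ref{th:lu}, along the lines of Morgenstern's Ramanujan diagrams~\cite{diagrams}, may therefore be possible. We are not aware of one. Lemma~\ref{lem:shear} also covers nonlinear $F$ and $G$.
\end{remark}

\section{Cayley graphs}\label{s:cayley}
\subsection{Preliminaries and prior work}
The Cayley graph of a finite group $\Gamma$ with respect to a symmetric multiset $\Sigma$ joins each $\gamma$ to $\sigma\gamma$ for all $\sigma\in\Sigma$. Its degree is $d=|\Sigma|$.

Kassabov proved that alternating groups and special linear groups of unbounded rank have bounded-degree Cayley graphs with $\lambda\le(1-\epsilon)d$~\cite{kassabovS,kassabovU}. Caprace and Kassabov obtained expanding generators of alternating groups from triangular polynomial automorphisms, using property~(T)~\cite{ck}. We use generators of the same kind. Jeronimo, Mittal, Roy, and Wigderson showed how to amplify such families to $\lambda\le d^{1/2+o(1)}$~\cite{jmrw}. For the groups below we remove the $o(1)$ term.

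\subsection{Cayley graphs from polynomial families}
Let $U^{(1)},\dots,U^{(m)}$ be flows with $m<q$. Choose distinct $a_0=0,a_1,\dots,a_m\in\F_q$. For $1\le j\le m$, let $\ell_j$ be the polynomial of degree $m$ with $\ell_j(a_j)=1$ and $\ell_j(a_i)=0$ for $i\ne j$. Then
\begin{equation}\label{eq:curve}
g_T=U^{(1)}_{\ell_1(T)}\cdots U^{(m)}_{\ell_m(T)}
\end{equation}
is a family with $g_{a_j}=U^{(j)}_1$. So any bounded set of such generators lies on a curve of bounded degree.

Let $K=\F_{q^e}$, and choose $\theta$ with $K=\F_p[\theta]$. We view $K^n$ as $\F_q^{en}$. With $E_{ij}$ denoting matrix units, put
\begin{align*}
N_1&=E_{12},&N_3&=\sum_{i\text{ odd}}E_{i,i+1},&N_5&=N_3^{\top},\\
N_2&=\theta E_{12},&N_4&=\sum_{i\text{ even}}E_{i,i+1},&N_6&=N_4^{\top}.
\end{align*}
These matrices have square zero, so $U^{(j)}_T=I+TN_j$ is a flow for $j\le6$. Let $U^{(7)}_T$ be the flow $z_1\add T$, and let $U^{(8)}_T$ be the flow $z_1\add Tz_2z_3$.

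\begin{lemma}\label{lem:gen}
For $n\ge3$, the maps $U^{(1)}_1,\dots,U^{(6)}_1$ generate $\SL_n(K)$. For $K=\F_q$, $q\ge9$, and $n\ge4$, the maps $U^{(1)}_1,\dots,U^{(8)}_1$ generate $\Alt(\F_q^n)$, and all $U^{(j)}_c$ with $c\in\F_q$ are even.
\end{lemma}
The proof is in Appendix~\ref{app:gen}.

\begin{theorem}\label{th:cayley}
Let $q\ge9$ and $d=2q$. For $n\ge3$ and $e\ge1$, the group $\SL_n(\F_{q^e})$ has a Cayley graph of degree $d$ with $\lambda\le101\sqrt d$. For $n\ge4$, the group $\Alt(q^n)$ has a Cayley graph of degree $d$ with $\lambda\le508\sqrt d$.
\end{theorem}
\begin{proof}
Take the multiset of all $g_a$ and $g_a^{-1}$, where $g_T$ is given by~\eqref{eq:curve} with $m=6$ or $m=8$, respectively. By Lemma~\ref{lem:gen}, it generates the required group. If the family has slope at most $D$, then Theorem~\ref{th:family} bounds all nontrivial eigenvalues by $2D\sqrt q=D\sqrt{2d}$.

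For $m=6$, the maps $g_T^{\pm1}$ are linear and have degree at most $36$ in $T$. Lemma~\ref{lem:degree} gives $D=71$.

For $m=8$, the maps $g_T^{\pm1}$ are quadratic in $\Z$. In $g_T$ the quadratic factor is applied first, so the degree in $T$ is at most $64$. In $g_T^{-1}$ it is applied last, so the degree in $T$ is at most $8+2\cdot56=120$. Lemma~\ref{lem:degree} gives $D=359$.
\end{proof}

\section{Block ciphers}\label{s:cipher}
\subsection{Preliminaries and prior work}
\begin{defn}[Almost $t$-wise independence]
A random permutation is \emph{$\epsilon$-close to $t$-wise independent} if the images of any $t$ distinct inputs are within total variation distance $\epsilon$ of a uniformly random tuple of distinct elements.
\end{defn}

Liu, Tessaro, and Vaikuntanathan proposed to prove this property for concrete ciphers with independent round keys, and established the case $t=2$ for several designs~\cite{ltv}. Larger $t$ was treated in~\cite{lptv} for variants with random S-boxes or with mixing layers removed.

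We consider the \emph{cubic Feistel cipher} on $\F_p^2$, which is the Feistel version of MiMC~\cite{mimc} with independent uniform round keys. Its rounds alternate between
\begin{align*}
\rho_k(x,y)&=(x+(y+k)^3,\ y),\\
\rho'_k(x,y)&=(x,\ y+(x+k)^3).
\end{align*}

\subsection{Independence from polynomial families}
\begin{lemma}\label{lem:plane}
For a prime $p\ge5$, the maps $x\add y^2$, $x\add y$, $x\add1$, and $y\add x$ generate $\Alt(\F_p^2)$.
\end{lemma}
The proof is in Appendix~\ref{app:plane}.

\begin{theorem}\label{th:cipher}
Let $p\ge5$ be prime and $t\le p^2-2$. After $2r$ rounds, the cubic Feistel cipher is $\frac12p^t(39/\sqrt p)^r$-close to $t$-wise independent.
\end{theorem}
\begin{proof}
All rounds are even permutations. Let $\pi$ be a unitary representation of $\Alt(\F_p^2)$ without nonzero invariant vectors. Put
\[
M=\frac1p\sum_k\pi(\rho_k\rho_0^{-1}),\qquad M'=\frac1p\sum_k\pi({\rho'_0}^{-1}\rho'_k).
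\]
The average of $\pi$ over two rounds is $\pi(\rho_0')M'M\pi(\rho_0)$.

The maps $\rho_k\rho_0^{-1}$ are $x\add3ky^2+3k^2y+k^3$. They generate the group $H$ of all maps $x\add f(y)$ with $\deg f\le2$, and they form a family of slope at most $2$. Let $H'$ be the corresponding group for $\rho'$. Let $P$ and $P'$ be the projections onto the invariants of $H$ and $H'$. By Theorem~\ref{th:family}, both $\|M-P\|$ and $\|M'-P'\|$ are at most $2/\sqrt p$.

Next take $\ell_1,\dots,\ell_4$ as in~\eqref{eq:curve} with $m=4$. Let $g_T=\sigma'_T\sigma_T$, where $\sigma_T$ is $x\add\ell_1(T)y^2+\ell_2(T)y+\ell_3(T)$ and $\sigma'_T$ is $y\add\ell_4(T)x$. By Lemma~\ref{lem:plane}, the $g_a$ generate $\Alt(\F_p^2)$. The maps $g_T^{\pm1}$ are quadratic and have degree at most $12$ in $T$, so the slope is at most $35$. Since $\sigma_a\in H$ and $\sigma'_a\in H'$,
\[
\|P'P\|=\Bigl\|P'\Bigl(\frac1p\sum_a\pi(g_a)\Bigr)P\Bigr\|\le\frac{35}{\sqrt p}.
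\]
Hence $\|M'M\|\le39/\sqrt p$.

Let $\Omega_t$ be the set of $t$-tuples of distinct points. The alternating group is transitive on $\Omega_t$, so we may take $\pi$ to be its action on balanced functions. After $2r$ rounds, the output distribution is within Euclidean distance $(39/\sqrt p)^r$ of the uniform one. Now apply the Cauchy--Schwarz inequality and $|\Omega_t|\le p^{2t}$.
\end{proof}

\begin{remark}
As $p\to\infty$, the theorem gives distance at most $1/2$ after $(4+o(1))t+2$ rounds, uniformly in $t$. Counting keys shows that $(2-o(1))t$ rounds are necessary. The result concerns independent round keys and does not imply computational pseudorandomness.
\end{remark}

\section{Conclusion}\label{s:concl}
We have shown that the dimension of a lifted multiplicity code bounds the second eigenvalue of its graph. This gave the following results, each with a question that remains open.
\begin{enumerate}
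\item Weil's bound holds in operator norm for polynomial families in any dimension. It is useful when the slope is below $\sqrt q$, and we do not know a substitute for generators that lie on no such curve.
\item Ustimenko's conjecture holds for all $k$ and $q$. The full spectrum of $D(k,q)$ is not determined by our method.
\item The groups $\Alt(q^n)$ and $\SL_n(\F_{q^e})$ have Cayley graphs within a constant factor of the Ramanujan bound. It remains to treat $\Alt(N)$ for all $N$ and to reach the constant $2$.
\item The cubic Feistel cipher is almost $t$-wise independent after a number of rounds that is optimal up to a constant factor. Our argument needs rounds whose inverses also have low degree, so it does not cover AES or the non-Feistel version of MiMC.
\end{enumerate}

\appendices
\section{Proof of Lemma~\ref{lem:gen}}\label{app:gen}
Write $s_j=U^{(j)}_1$, and let $\Gamma$ be the group generated by the maps under consideration.

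\emph{Special linear groups.} The elements $s_3s_5^{-1}s_3$ and $s_4s_6^{-1}s_4$ are signed permutation matrices. Their underlying permutations are $(12)(34)\cdots$ and $(23)(45)\cdots$. The product of these is an $n$-cycle $c$ with $c(1)=2$. Conjugating $s_1$ and $s_2$ therefore gives $I+uE_{i,c(i)}\in\Gamma$ for all $i$ and $u\in\{1,\theta\}$. For distinct $i,j,k$,
\[
[I+uE_{ij},\,I+u'E_{jk}]=I+uu'E_{ik}.
\]
Following the cycle $c$, we obtain $I+uE_{ij}\in\Gamma$ for all $i\ne j$ and $u\in\{1,\theta\}$. By the same identity, the set of $u$ for which all $I+uE_{ij}$ lie in $\Gamma$ is a ring. It equals $K$, so $\Gamma=\SL_n(K)$.

\emph{Alternating groups.} Each $U^{(j)}_c$ has order dividing $p$, and the number of points it moves is a multiple of $q$. So it is even, both for odd $p$ and for $4\mid q$.

By the first part, $\Gamma$ contains $\SL_n(\F_q)$. It also contains $s_7$ and hence all translations, so it is $2$-transitive. Let $\mathcal F$ be the additive group of those $f\in\F_q[z_3,\dots,z_n]$ for which $z_1\add f$ lies in $\Gamma$. It contains the constants.

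Conjugation by signed permutation matrices shows that $\Gamma$ contains $z_2\add f$ for $f\in\mathcal F$, and $z_1\add z_2z_i$ for $i\ge3$. The commutator of these two maps is $z_1\add\pm z_if$. Hence $\mathcal F$ contains every polynomial, including the indicator of $z_3=\dots=z_n=0$.

So some element of $\Gamma$ moves exactly the points of the $(z_1,z_2)$-plane. A conjugate of it moves exactly the points of the $(z_3,z_4)$-plane. The two supports share one point, so the commutator of these elements is a $3$-cycle. A primitive group that contains a $3$-cycle contains the alternating group~\cite[Theorem~3.3A]{dm}.\qed

\section{Proof of Lemma~\ref{lem:plane}}\label{app:plane}
The four maps have odd order, so they are even. The group they generate contains $\SL_2(\F_p)$ and all maps $x\add f(y)$ with $\deg f\le2$. By conjugation it also contains all maps $y\add f(x)$ with $\deg f\le2$.

Take three distinct points. An element of $\SL_2(\F_p)$ makes their $y$-coordinates distinct. A map $x\add f(y)$ then makes their $x$-coordinates equal to $0,1,2$, and a map $y\add f(x)$ makes their $y$-coordinates zero. So the group is $3$-transitive.

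By the classification of finite $3$-transitive groups~\cite{cameron}, such a group contains the alternating group unless its degree is a power of $2$, is one more than a prime power, or lies in $\{11,12,22,23,24\}$. Here the degree $p^2$ is odd and at least $25$. Moreover, $p^2-1$ is divisible by $6$ and so is not a prime power. Thus the group is $\Alt(\F_p^2)$.\qed

\end{document}
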